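\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newenvironment{rmk}{\par\medskip\noindent{\bf Remark}\ }{\hfill$\Box$\par\medskip}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\m}{\mathfrak m}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Collapsing, isometry groups, and invariant Einstein metrics]{Collapsing, isometry groups, and invariant Einstein metrics on 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a large finite group acting on a closed $4$-manifold, we find a topological obstruction to the existence of an invariant Einstein metric. It comes from the fundamental group of the complement of the branch surface, and needs no second cohomology.

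In particular, for every sufficiently large integer $p$, the standard $4$-sphere has infinitely many smooth actions of $\Z_p$ which preserve no Einstein metric. Every $m\C P_2\#n\overline{\C P}_2$ and every $m(S^2\times S^2)$ has infinitely many such actions of $\Z_p\oplus\Z_p$ for all large $p$.

The main analytic step shows that negative Einstein $4$-manifolds of bounded Euler characteristic can have isometry groups of unbounded order only by collapsing to dimension at most one.
\end{abstract}
\maketitle

\section{Introduction}

This article starts from the work of C. Sung \cite{Sung} on $G$-monopole classes, and pursues the geometric question behind it. Let a finite group $G$ act smoothly and effectively on a closed connected oriented 4-manifold $M$. Averaging gives many $G$-invariant metrics, and one asks whether one of them is \emph{Einstein}, that is, satisfies $Ric=\lambda g$ for a constant $\lambda$.

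The Hitchin--Thorpe inequality $2\chi(M)\geq 3|\tau(M)|$ is necessary, but it does not see the action. For simply connected $M$, the obstructions known to us which do see the action all come from the Seiberg--Witten estimates of C. LeBrun \cite{LB}. I. \c{S}uvaina \cite{Suv} and M. Ishida and \c{S}uvaina \cite{IS} applied them to quotients of free actions. Sung reached non-free actions by proving that a $G$-monopole class $c_1$ and an invariant Einstein metric together force
$$2\chi(M)+3\tau(M)\geq \tfrac23 (c_1^+)^2 .$$
In this way he found actions without invariant Einstein metrics on certain sums $m\C P_2\#n\overline{\C P}_2$ with many summands. An inequality of this form can say nothing about $S^4$, which has no second cohomology.

We approach the question through the order of $G$. The hard case is $\lambda<0$, where the isometry group is finite by Bochner's theorem. For holomorphic automorphisms of surfaces of general type, G. Xiao \cite{Xiao} bounded the order by a topological quantity, as Hurwitz did for curves. The Riemannian bounds of A. Katsuda \cite{Kat} and X. Dai, Z. Shen, and G. Wei \cite{DSW} depend instead on geometric data such as the injectivity radius. For an unknown metric with $Ric=-3g$, all we have is the Chern--Gauss--Bonnet formula
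\begin{equation}\label{GB}
8\pi^2\chi(M)=\int_M|Rm|^2\,d\mu,\qquad |Rm|^2=|W|^2+6 ,
\end{equation}
together with the following estimates of J. Cheeger and G. Tian. We write $T_r(U)$ for the open $r$-neighborhood of a set $U$, and $v(x)=\Vol B_1(x)$.

\begin{thm}[{\cite[Theorems 0.8 and 1.26]{CT}}]\label{CT}
There are constants $\delta,v_0,C_0>0$ such that the following hold on every closed oriented 4-manifold with $Ric=-3g$.
\begin{enumerate}
\item[(i)] If $r\leq1$ and $\int_{B_r(x)}|Rm|^2d\mu\leq\delta$, then $|Rm|\leq C_0r^{-2}$ on $B_{r/2}(x)$.
\item[(ii)] If $U$ is open, and $v(x)\leq v_0$ and $\int_{B_1(x)}|Rm|^2d\mu\leq\delta$ for all $x\in T_1(U)$, then
$$\int_U|Rm|^2\,d\mu\leq C_0\Vol(T_1(U)\setminus U).$$
\end{enumerate}
\end{thm}

Cheeger and Tian deduce that some unit ball is noncollapsed, provided that $\chi$ is bounded and the total volume is not small. In our problem the total volume does become small, and most of the work goes into that case.

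The aim of this paper is to derive an obstruction from these estimates. We show that if $Ric=-3g$, $\chi$ is bounded, and the order of the isometry group tends to infinity, then all pointed Gromov--Hausdorff limits have dimension at most one (Theorems \ref{collapse} and \ref{isom}). No bound on the curvature or the diameter is assumed. This restricts the fundamental groups of branched covers of $M/G$, even when $M$ is simply connected (Theorem \ref{obstruction}).

Our main application is Theorem \ref{main}. \emph{For every sufficiently large $p$, prime or not, the standard $S^4$ has infinitely many smooth $\Z_p$-actions which preserve no Einstein metric.} They are found among the classical counterexamples to the four-dimensional Smith conjecture. We obtain the same conclusion for $\Z_p\oplus\Z_p$ on $m\C P_2\#n\overline{\C P}_2$ and $m(S^2\times S^2)$, with no restriction on $m$ and $n$. To our knowledge, no finite group action without an invariant Einstein metric was known on $S^4$, $\C P_2$, or $S^2\times S^2$.

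Unlike the obstruction of \cite{Sung}, ours depends only on the topological type of the action. It also excludes invariant Ricci solitons. We do not claim that it excludes the quasi-nonsingular Ricci flows treated in \cite{Sung}, and our lower bound for $p$ is not explicit.

\section{Collapsed limits and local Killing fields}

In this section and the next, $M_i$ is a sequence of closed connected oriented 4-manifolds with
\begin{equation}\label{seq}
Ric=-3g,\qquad \chi(M_i)\leq E .
\end{equation}
We pass to subsequences without comment, and $C$ denotes various constants.

Given $x_i\in M_i$, the spaces $(M_i,x_i,d\mu/v(x_i))$ converge in the pointed measured Gromov--Hausdorff sense to a space $(Z,z,\m)$, which we call a \emph{limit}. There is an integer $k=\dim Z$ such that almost every point has tangent cone $\R^k$ \cite{CN}, and $k\leq3$ exactly when $v(x_i)\to0$ \cite{CC}. If $k\leq1$, then $Z$ is a point or a 1-manifold, possibly with boundary \cite{KL}. Minimal geodesics in $Z$ do not branch \cite{Deng}.

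By (\ref{GB}), the measures $|Rm|^2d\mu$ converge to a finite measure on $Z$. Let $S$ be the finite set of its atoms of mass at least $\delta$. By Theorem \ref{CT}(i), the curvature of $M_i$ stays bounded near each point of $Z\setminus S$. In the limit the bound is $C\,d(\cdot,S)^{-2}$ near $S$, and is uniform outside any neighborhood of $S$.

Suppose that $1\leq k\leq3$. We recall the description of $Z\setminus S$ due to K. Fukaya \cite{F1,F2}; see also \cite{CFG} and \cite[\S3]{SZ}. Locally $Z\setminus S$ is a quotient $U/\mathcal G$. The \emph{chart} $U$ is a smooth limit of balls in tangent spaces of $M_i$ with the pulled-back metrics, so it has $Ric=-3g$. The local Lie group $\mathcal G$ of isometries is the limit of the pseudogroups of short loops, and its Lie algebra $\mathfrak n$ is nilpotent of dimension $j=4-k$.

The principal orbits form an open dense subset $Z_0$ of full measure, which is a smooth Riemannian $k$-manifold. Isotropy is constant along the interior of a minimal geodesic and is no larger there than at the ends. Hence a minimal geodesic which joins two points of $Z_0$ and misses $S$ lies in $Z_0$.

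The normalized counting measures of the pseudogroups converge to a Haar measure. Thus $\m=\rho\,\vol_k$, where on each chart
\begin{equation}\label{rho}
\rho=|K_1\wedge\cdots\wedge K_j|
\end{equation}
for a suitable basis $K_1,\dots,K_j$ of $\mathfrak n$. The part of $Z\setminus S$ where $\rho>0$ is an orbifold. There the Laplacian $\Delta$ of a chart acts on invariant functions by $\rho^{-1}\operatorname{div}(\rho\nabla\,\cdot\,)$, so we may integrate by parts with respect to $\m$.

Applying the Bochner formula to the volume of the orbits is an idea used by X. Rong \cite{Rong}, A. Naber and G. Tian \cite{NT}, and J. Lott \cite{Lott}. We need it in the following form.

\begin{lem}\label{bochner}
Let $K_1,\dots,K_j$ be linearly independent commuting Killing fields on a connected 4-manifold with $Ric=-3g$, and define $\rho$ by (\ref{rho}). Then $\Delta\log\rho\geq3j$ wherever $\rho>0$. Moreover
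$$\hat\rho:=|(K_1,\nabla K_1)\wedge\cdots\wedge(K_j,\nabla K_j)|$$
satisfies $\rho\leq\hat\rho$ and $|\nabla\log\hat\rho|\leq C(1+|Rm|)$.
\end{lem}
\begin{proof}
Put $G_{ab}=\langle K_a,K_b\rangle$, so that $\rho^2=\det(G_{ab})$. After a constant change of basis, the $K_a$ are orthonormal at the given point. We have $\frac12\Delta G_{aa}=|\nabla K_a|^2+3|K_a|^2$ and $\nabla G_{ab}=-2\nabla_{K_a}K_b$. Hence
$$\Delta\log\rho=\frac12\sum_a\Delta G_{aa}-\frac12\sum_{a,b}|\nabla G_{ab}|^2
=3j+\sum_b\Big(|\nabla K_b|^2-2\sum_a|\nabla_{K_a}K_b|^2\Big).$$
Since $G_{ab}$ is constant on orbits, $\nabla_{K_a}K_b$ is normal to them. As $\nabla K_b$ is skew, each bracket is nonnegative.

The second assertion holds because $(K,\nabla K)$ satisfies a linear first order system, the same for every Killing field $K$, whose coefficients are bounded by $C(1+|Rm|)$.
\end{proof}

To use this on $Z$, we must control $\rho$ near the points where curvature concentrates.

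\begin{lem}\label{bounded}
If $k=2$ or $3$, then $\rho$ is bounded near $S$, and $\m(B_r(s))\leq Cr^2$ for $s\in S$ and small $r$.
\end{lem}
\begin{proof}
Fix $z_0$ and $\eta>0$ with $\overline B_{4\eta}(z_0)\subset Z_0$, and let $x\in Z_0$ be within $\eta$ of $S$. The constants below do not depend on $x$. Since geodesics do not branch, the points reached from $x$ by a minimal geodesic through a given $s\in S$ lie on one curve. As $k\geq2$, almost every $y\in B_\eta(z_0)$ is joined to $x$ by a minimal geodesic in $Z_0$. Let $d\geq2\eta$ be its length.

Along this geodesic let $J(r)$ be the density of $\vol_k$ in polar coordinates at $x$, and put $\alpha=(\log\rho)'$ and $\beta=(\log J)'$. Lift $r=d(x,\cdot)$ to the charts. Its Hessian has trace $\alpha$ along the orbits, and trace $\beta$ on the $k-1$ horizontal directions normal to $\nabla r$. So $\Delta r=\alpha+\beta$, and the identity $(\Delta r)'+|\nabla^2r|^2=3$ gives
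$$(\alpha+\beta)'+\frac{\beta^2}{k-1}\leq3 .$$
Multiply by $r$ and use $r\beta^2/(k-1)\geq2\beta-(k-1)/r$. We get
$$\frac{d}{dr}\Big(r\Delta r+\log\frac{J}{\rho\,r^{k-1}}\Big)\leq3r ,$$
and integration from $0$ yields
\begin{equation}\label{ricc}
r\Delta r+\log\frac{J}{\rho\,r^{k-1}}\leq k-1-\log\rho(x)+\frac32r^2 .
\end{equation}

Since $(\Delta r)'+\frac13(\Delta r)^2\leq3$ on $(0,d)$, we also have $-3\coth(d-r)\leq\Delta r\leq3\coth r$. For $d-\eta\leq r\leq d$ the geodesic lies in $B_{2\eta}(z_0)$, where $\rho$ is bounded above and below. Therefore (\ref{ricc}) gives $J(d-\eta)\leq C/\rho(x)$, and the upper bound for $\Delta r$ gives $J(d)\leq C/\rho(x)$. Integrating in polar coordinates, we find $\vol_k B_\eta(z_0)\leq C/\rho(x)$. This bounds $\rho(x)$.

Now let $y\in Z_0$ be at a small distance $t$ from $s\in S$. By O'Neill's formula, $Z_0\cap B_{t/4}(y)$ has sectional curvature at least $-Ct^{-2}$. Its points are joined to $y$ by minimal geodesics in $Z_0$, so its volume is at most $Ct^k$ by Bishop's inequality. Since $Z$ is locally doubling, a bounded number of these balls covers each dyadic annulus about $s$. Summing gives $\m(B_r(s))\leq Cr^k\leq Cr^2$.
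\end{proof}

\begin{thm}\label{infinite}
A limit of dimension $2$ or $3$ has infinite measure.
\end{thm}
\begin{proof}
Here $j\leq2$, so $\mathfrak n$ is abelian and Lemma \ref{bochner} applies. Equation (\ref{rho}) determines $K_1\wedge\cdots\wedge K_j\in\Lambda^j\mathfrak n$ up to sign, so $\hat\rho$ is well defined on $Z\setminus S$. The curvature is bounded outside a large ball, and hence $\log\rho\leq C(1+d(z,\cdot))$ there.

Choose $c$ so that $u=\max(\log\rho-c,0)$ is not identically zero. This function is supported in the orbifold part of $Z\setminus S$. For every Lipschitz $\phi$ with compact support in $Z\setminus S$,
\begin{equation}\label{cacc}
3\int\phi^2u\,d\m\leq\int\phi^2u\,\Delta\log\rho\,d\m
=-\int\langle\nabla(\phi^2u),\nabla u\rangle\,d\m\leq\int u^2|\nabla\phi|^2d\m .
\end{equation}
Let $\phi$ increase from $0$ to $1$ linearly in $\log d(\cdot,S)$ on $\{\sigma^2\leq d(\cdot,S)\leq\sigma\}$, and decrease from $1$ to $0$ linearly in $d(z,\cdot)$ on $B_{2R}(z)\setminus B_R(z)$. By Lemma \ref{bounded} and the linear growth of $u$, the right side of (\ref{cacc}) is at most
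$$\frac{C}{|\log\sigma|}+C\,\m(Z\setminus B_R(z)).$$
If $\m(Z)<\infty$, this tends to $0$ as $\sigma\to0$ and $R\to\infty$. Then $u\equiv0$, a contradiction.
\end{proof}

In dimension one, growth of the density forces the orbits to expand in every direction.

\begin{lem}\label{ode}
Let $k=1$, and let $r\to\infty$ be an arclength coordinate on an end of $Z$ along which $\rho$ is unbounded. Then for large $r$ the shape operator $A=\nabla\partial_r$ of the orbits satisfies $\frac13\leq A\leq C$. In particular $\rho(r)\geq ce^r$ for some $c>0$.
\end{lem}
\begin{proof}
Far out in the end, the metric of a chart is $dr^2+h(r)$, where $h(r)$ is locally a left-invariant metric on $\R^3$ or on the Heisenberg group. The eigenvalues of $Ric_h$ are $\frac12\nu^2(-1,-1,1)$, where $\nu\equiv0$ in the first case and $\nu>0$ in the second. With $H=\operatorname{tr}A=(\log\rho)'$, the Einstein equation gives
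\begin{equation}\label{evol}
A'+HA=Ric_h+3,\qquad H'+|A|^2=3,\qquad H^2-|A|^2=6-\tfrac12\nu^2 .
\end{equation}
The curvature, and hence $A'+A^2$, is bounded on a half-line. So $A$ is bounded for large $r$, and by the last equation so is $\nu$. The second equation gives $H\leq4$ for large $r$.

We claim that $\limsup\nu^2\leq2$. In the Heisenberg case, let $\ell$ be the length of a central Killing field and $e$ its direction. Then $\nu$ is a constant multiple of $\ell^2/\rho$. We have $(\log\ell)'=\langle Ae,e\rangle$ and
$$(\log\ell)''=\langle A'e,e\rangle+2|Ae|^2-2\langle Ae,e\rangle^2\geq\langle A'e,e\rangle .$$
As $\Delta=\partial_r^2+H\partial_r$ on functions of $r$, (\ref{evol}) gives $\Delta\log\ell\geq3+\frac12\nu^2$ and $\Delta\log\rho=9-\frac12\nu^2$. Hence
$$\Delta\log\nu\geq\tfrac32\nu^2-3 .$$
If $\limsup\nu>0$, there is a sequence $r_l\to\infty$ along which $\nu\to\limsup\nu$, $(\log\nu)'\to0$, and $\limsup(\log\nu)''\leq0$. The claim follows.

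Thus $(\rho A)'\geq\frac32\rho$ for $r\geq r_0$, in a parallel frame. Taking the trace shows that $\rho$ is convex, so $\rho\to\infty$. Since $H\leq4$, integration gives
$$A(r)\geq\frac{\rho(r_0)}{\rho(r)}A(r_0)+\frac32\int_{r_0}^re^{-4(r-t)}\,dt .$$
The right side tends to $\frac38$. So eventually $A\geq\frac13$ and $H\geq1$.
\end{proof}

\section{Small volume and large isometry groups}

We keep the assumption (\ref{seq}). Let $P_i\subset M_i$ be the set of centers of a maximal family of disjoint unit balls on each of which $\int|Rm|^2d\mu>\delta/2$. By (\ref{GB}), $P_i$ has at most $16\pi^2E/\delta$ points. If $d(x,P_i)\geq2$, then $\int_{B_1(x)}|Rm|^2d\mu\leq\delta/2$ and $|Rm|(x)\leq C_0$.

We need a way to measure how far a space is from being one-dimensional. The \emph{excess} of three points is the sum of their two smaller mutual distances minus the largest. For a point $x$ of a proper length space, let $w(x)$ be the largest excess of three points of $\overline B_1(x)$. The function $w$ is $6$-Lipschitz, and is continuous under pointed Gromov--Hausdorff convergence. It vanishes on a line or a half-line. It is positive everywhere on a limit of dimension $k\geq2$, since points with tangent cone $\R^k$ are dense.

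The next lemma says that near a thin place there is always a wider place of much larger volume.

\begin{lem}\label{neck}
Suppose that $\Vol M_i\to0$, $\diam M_i\to\infty$, $w(x_i)\to0$, and $d(x_i,P_i)\to\infty$. Let $\eta>0$. Then along a subsequence there are an integer $L\geq2$ and points $y_i\in B_L(x_i)$ such that
\begin{enumerate}
\item[(a)] $w>w(x_i)$ on $B_1(y_i)$,
\item[(b)] $v(x_i)\leq\eta L^{-3}v(y_i)$,
\item[(c)] every $1$-separated subset of $B_{3L}(x_i)$ has at most $10L$ points.
\end{enumerate}
\end{lem}
\begin{proof}
The limit $(Z,z,\m)$ is noncompact and has $w(z)=0$, so it is a line or a half-line. Also $S=\emptyset$. Thus (c) holds for any fixed $L$ when $i$ is large.

Theorem \ref{CT}(ii), applied to $B_R(x_i)$, gives
$$6\,\m(B_R(z))\leq C_0\,\m(B_{R+1}(z)\setminus B_R(z))$$
for every $R$. So $\m(B_R(z))$ grows exponentially, and $\rho$ is unbounded along some end. Choose the coordinate $r$ with $r(z)=0$ and $r\to+\infty$ in that end. Fix $a\geq3$ so that the conclusion of Lemma \ref{ode} holds for $r\geq a-1$. Let $b>a+2$ be an integer to be chosen.

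By the fibration theorem (\cite[\S2]{CFG}, \cite[\S3]{SZ}), a region of $M_i$ fibers over $[a-1,b+2]$ by a map $f_i$ whose lifts converge smoothly to $r$ on the charts. The fibers are connected, and their intrinsic diameters $D_i(t)=\diam f_i^{-1}(t)$ tend to $0$. For large $i$, the flow of $\nabla f_i/|\nabla f_i|^2$ expands lengths in the fibers at a rate between $\frac14$ and $C$. Hence
\begin{equation}\label{D}
D_i(t)\geq e^{(t-a)/4}D_i(a)\qquad\text{for }t\geq a .
\end{equation}

We compare $w$ with these diameters. Every point of $\overline B_1(x_i)$ is reached from $F=f_i^{-1}(a)$ by a minimal normal geodesic of length at most $a+2$, which starts into the side $\{f_i<a\}$. The curvature of $M_i$ and the second fundamental form of $F$ are bounded. So the normal exponential map on that side, at any time $t\leq a+2$, is $C_a$-Lipschitz on $F$, where $C_a$ does not depend on $b$ or on large $i$. Two points of $\overline B_1(x_i)$ at distances $t_1,t_2$ from $F$ are therefore at a distance between $|t_1-t_2|$ and $|t_1-t_2|+C_aD_i(a)$ from each other. This gives
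\begin{equation}\label{upper}
w(x_i)\leq2C_aD_i(a).
\end{equation}

Next let $f_i(y)=t\in[b-\frac32,b+\frac32]$ and $D=D_i(t)$. The flow makes $f_i^{-1}[t-3D,t+3D]$ bi-Lipschitz to a Riemannian product, with constant tending to $1$. In the product, take two points of the middle fiber at distance $D$, and their midpoint moved a distance $D$ along the axis. The excess of this triple is $D$. Hence for large $i$,
\begin{equation}\label{lower}
w(y)\geq\tfrac12D_i(t).
\end{equation}

Take $y_i\in f_i^{-1}(b)$ and $L=b+1$. If $b$ is large, (\ref{D}), (\ref{upper}), and (\ref{lower}) give (a). Finally $v(y_i)/v(x_i)$ tends to $\int_{b-1}^{b+1}\rho\,dr\geq ce^b$, which gives (b) for large $b$.
\end{proof}

\begin{thm}\label{collapse}
Let $M_i$ satisfy (\ref{seq}), and suppose that $\Vol M_i\to0$. Then every limit, for any choice of base points, has dimension at most one.
\end{thm}
\begin{proof}
Suppose that some limit $(Z,z)$ has dimension $2$ or $3$. By Theorem \ref{infinite} it is noncompact, so $\diam M_i\to\infty$. We may assume that $P_i=\{s_i^1,\dots,s_i^N\}$, and that each $(M_i,s_i^a)$ has a limit $(Z^a,\m^a)$. Let $I$ be the set of indices $a$ with $\dim Z^a\geq2$. Then $w>0$ on $Z^a$ for $a\in I$, and $w\equiv0$ on $Z^a$ for $a\notin I$. We will find $a\in I$ with $\m^a(Z^a)<\infty$.

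Let $\eta>0$ be a small universal constant, fixed below. Call $x\in M_i$ \emph{dominated} if there are an integer $L\geq2$ and $y\in B_L(x)$ satisfying (a), (b), and (c) of Lemma \ref{neck}. We claim that for every sufficiently small $\epsilon>0$, all points of
$$Q_i=\{x\in M_i\mid w(x)=\epsilon\}$$
are dominated when $i$ is large.

Otherwise there are $\epsilon_l\to0$ and undominated points $x_l\in M_{i_l}$ with $w(x_l)=\epsilon_l$, where $i_l$ may be taken as large as we like. We take it so large that $w<\epsilon_l$ on $B_l(s^a_{i_l})$ for $a\notin I$. Then $d(x_l,s^a_{i_l})\to\infty$ for $a\notin I$. The same holds for $a\in I$, because $w>0$ on $Z^a$. This contradicts Lemma \ref{neck} and proves the claim.

Fix such an $\epsilon<w(z)$ and put $W_i=\{w>\epsilon\}$, which is nonempty for large $i$. Let $\{x_\alpha\}$ be a maximal $1$-separated subset of $Q_i$, with the corresponding $L_\alpha$ and $y_\alpha$. By (a), the balls $B_1(y_\alpha)$ lie in $W_i$. By (c), those with $L_\alpha=L$ overlap with multiplicity at most $10L$. The balls $B_2(x_\alpha)$ cover $T_1(Q_i)$, so volume comparison and (b) give
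\begin{equation}\label{layer}
\Vol T_1(Q_i)\leq C\sum_\alpha v(x_\alpha)\leq C\eta\sum_{L\geq2}\frac{10L}{L^3}\Vol W_i\leq C\eta\Vol W_i .
\end{equation}

Now apply Theorem \ref{CT}(ii) to $U_i=W_i\setminus\overline{T_3(P_i)}$. For large $i$, $W_i$ misses $B_5(s_i^a)$ whenever $a\notin I$. Hence both $W_i\setminus U_i$ and $T_1(U_i)\setminus U_i$ are contained in $T_1(Q_i)\cup\bigcup_{a\in I}\overline B_3(s_i^a)$. Since $|Rm|^2\geq6$, we obtain
\begin{equation}\label{wide}
\Vol W_i\leq C\Vol T_1(Q_i)+C\sum_{a\in I}v(s_i^a).
\end{equation}
The constants in (\ref{layer}) and (\ref{wide}) are universal. So for small $\eta$ the first term on the right can be absorbed, and
$$0<\Vol W_i\leq C\sum_{a\in I}v(s_i^a).$$

In particular $I\neq\emptyset$. Along a subsequence independent of $\epsilon$, one index $a\in I$ maximizes $v(s_i^a)$. Dividing by this volume and passing to the limit gives $\m^a(\{w>\epsilon\})\leq CN$. As $\epsilon\to0$ these sets exhaust $Z^a$. Thus $\m^a(Z^a)\leq CN$, contrary to Theorem \ref{infinite}.
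\end{proof}

A large isometry group forces the hypothesis of this theorem.

\begin{thm}\label{isom}
Let $M_i$ satisfy (\ref{seq}), and suppose that $|\Isom(M_i)|\to\infty$. Then $\Vol M_i\to0$. Consequently every limit has dimension at most one.
\end{thm}
\begin{proof}
Suppose that $\Vol M_i$ is bounded below along a subsequence. Either $\max v>v_0$, or Theorem \ref{CT}(ii) applies to the complement of $\overline{T_3(P_i)}$ and gives $\Vol M_i\leq C\max v$. In both cases there are $x_i$ with $v(x_i)$ bounded below.

By \cite{And,BKN}, the limit $(Z,z)$ is then a complete Einstein orbifold with finitely many singular points, and the convergence is smooth off a finite set. Its volume is finite by (\ref{GB}), and its curvature is bounded by Theorem \ref{CT}(i). Moving $x_i$ slightly, we may assume that the convergence is smooth near $z$.

Let $e_i$ be an orthonormal frame at $x_i$. For fixed small $r$, the $r$-balls about the points of the orbit of $x_i$ have volume bounded below, and $\Vol M_i$ is bounded above. So the orbit of $e_i$ is covered by a bounded number of $r$-balls in the frame bundle. The isometry group acts freely on frames. By the pigeonhole principle there are isometries $\gamma_i\neq1$ with
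$$0<\delta_i:=d(\gamma_ie_i,e_i)\to0 .$$
On each compact connected region of smooth convergence containing $z$, $\gamma_i$ moves all frames by $O(\delta_i)$. The vector fields $\delta_i^{-1}\exp_x^{-1}(\gamma_ix)$ therefore subconverge to a Killing field $K$ with nonzero $1$-jet at $z$. It extends over the remaining finite set in the uniformizing charts, because $(K,\nabla K)$ solves a linear system with smooth coefficients there.

By Lemma \ref{bochner}, $\Delta\log|K|\geq3$ and $\log|K|\leq C(1+d(z,\cdot))$. Thus (\ref{cacc}) holds for $u=\max(\log|K|-c,0)$ and the Riemannian measure. Using only the cutoff at infinity and the finiteness of the volume, we get $u\equiv0$ for every $c$. So $K=0$, a contradiction.
\end{proof}

\section{Branched covers and actions without Einstein metrics}

Let $p\geq3$. We call an action of a finite group $G$ on $M$ \emph{$p$-standard} if every nontrivial isotropy representation is equivalent to that of $\Z_p\oplus0$ or $\Z_p\oplus\Z_p$ on $\C\oplus\C$ by rotations of the factors. Then $M/G$ is a manifold, and $M\to M/G$ is branched along a surface with transverse double points.

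Let $M_0\subset M$ be the union of the free orbits. For a positive integer $q$, put
$$\Gamma_q=\pi_1(M_0/G)\big/\langle\!\langle\,\mu^q\mid\mu\text{ a meridian of the branch surface}\,\rangle\!\rangle .$$
This group depends only on the topological type of the action. For $q=p$ it is the orbifold fundamental group of $M/G$, which is $G$ when $M$ is simply connected. For $q<p$ it can be very large.

\begin{thm}\label{obstruction}
For every $E$ there is $N(E)$ with the following property. Let $M$ be a closed connected oriented 4-manifold with $\chi(M)\leq E$, and with a smooth $p$-standard action of a group $G$ of order greater than $N(E)$. If $M$ has a $G$-invariant Einstein metric, or more generally a $G$-invariant Ricci soliton, then for each $q<p$ the group $\Gamma_q$ acts on a tree without inversions and with virtually nilpotent vertex stabilizers.
\end{thm}
\begin{proof}
We use the principle that a branched cover with cone angles at most $2\pi$ inherits lower curvature bounds. K. Grove and B. Wilking \cite{GW} used it for sectional curvature to show that certain singular circles are unknotted.

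Give $O=M/G$ the quotient metric. Let $X_0$ be the regular cover of $M_0/G$ with group $\Gamma_q$, and let $X$ be its metric completion. Then $X$ is a proper length space on which $\Gamma_q$ acts properly by isometries, with quotient $O$. It is simply connected. Indeed $\pi_1(X_0)$ maps onto $\pi_1(X)$, and is generated by conjugates of the loops $\mu^q$, which contract in $X$.

A minimal geodesic between points of $X_0$ stays in $X_0$. To see this, consider the first point at which it would leave. The tangent cone there is $\R^2\times C_\theta$ or a finite quotient of $C_\theta\times C_\theta$, where $C_\theta$ is a flat cone of angle $\theta\leq2\pi q/p<2\pi$. In the second case no line passes through the vertex. In the first case every such line lies in $\R^2$. But fixed sets in $M$ are totally geodesic, so our geodesic arrives in a direction not tangent to $\R^2$. In either case it cannot be minimal.

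It follows that if $Ric\geq-3g$, the usual proof of the Bishop--Gromov inequality works on $X$. In particular each ball of radius $4$ is covered by a universal number of unit balls. The Margulis lemma of E. Breuillard, B. Green, and T. Tao \cite[Corollary 11.17]{BGT} requires only this covering property. It gives a universal $\epsilon>0$ such that
\begin{equation}\label{marg}
\langle\,\gamma\in\Gamma_q\mid d(\gamma x,x)<24\epsilon\,\rangle\ \text{ is virtually nilpotent for every }x\in X .
\end{equation}

If $Ric\geq0$, rescale so that $\diam O<\epsilon$. Then the group in (\ref{marg}) is all of $\Gamma_q$, and a point serves as the tree.

Suppose next that $Ric+\frac12\mathcal L_Vg=\lambda g$ with $\lambda>0$. After averaging, $V$ is $G$-invariant and lifts to $X_0$. Along a minimal geodesic $\sigma$ of length $d$ in $X_0$ we have $\int Ric(\dot\sigma,\dot\sigma)\geq\lambda d-2\max|V|$, while the second variation formula bounds this integral independently of $d$. So $X$ is compact and $\Gamma_q$ is finite. Compact steady and expanding solitons are Einstein \cite{Per}. Thus only the case $Ric=-3g$ remains.

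In that case fix $o\in O$, and put $f=d(o,\cdot)$ and $I_l=((l-1)\epsilon,(l+1)\epsilon)$ for $l\in\Z$. We claim that if $N(E)$ is large enough, then each component of each $f^{-1}(I_l)$ lies in the open $12\epsilon$-ball about any of its points.

If not, there is a sequence of counterexamples with $|G_i|\to\infty$. In each $O_i$ there is a path from the center of a $12\epsilon$-ball to its boundary, inside the closed ball, along which $f_i$ oscillates by at most $2\epsilon$. By Theorem \ref{isom} and equivariant convergence \cite{FY}, the limit of $O_i$ based at the centers is a quotient of a point or a 1-manifold by a closed group of isometries. So it is again a point or a 1-manifold. The limit of the paths contains a minimal segment of length $12\epsilon$. After subtracting constants, $f_i$ converges to a function whose oscillation on this segment is at most $2\epsilon$.

Consider the two points of the segment at distance $3\epsilon$ from its ends. At least one of them is at distance $3\epsilon$ or more from the limit of $o_i$, if that limit exists. The minimal geodesics toward $o_i$ give a geodesic of length $3\epsilon$ from this point, along which the function decreases at unit speed. This geodesic stays in the segment, which is a contradiction. The claim is proved.

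Lift $f$ to $X$. The components of the sets $f^{-1}(I_l)\subset X$ form a cover by connected open sets, of multiplicity at most two. Its nerve is a connected graph, and it is a tree because $X$ is simply connected. The group $\Gamma_q$ acts on it preserving $l$, hence without inversions.

Let $U$ be one of these components and $x\in U$. By the claim, $U$ is covered by the $12\epsilon$-balls about the orbit of $x$. If $\gamma U=U$, a path in $U$ from $x$ to $\gamma x$ gives a chain of overlapping such balls. So $\gamma$ belongs to the group in (\ref{marg}), and the stabilizer of $U$ is virtually nilpotent.
\end{proof}

We now exhibit actions which violate this condition.

\begin{thm}\label{main}
\mbox{}
\begin{enumerate}
\item[(i)] For every sufficiently large integer $p$, the standard $S^4$ has infinitely many topologically inequivalent smooth semifree $\Z_p$-actions, none of which preserves an Einstein metric.
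\item[(ii)] Let $M$ be $m\C P_2\#n\overline{\C P}_2$ or $m(S^2\times S^2)$, where $m,n\geq0$. For every integer $p$ which is sufficiently large in terms of $\chi(M)$, $M$ has infinitely many topologically inequivalent smooth $\Z_p\oplus\Z_p$-actions, none of which preserves an Einstein metric.
\end{enumerate}
These actions preserve no Ricci soliton either. The same is true of every smooth action topologically equivalent to one of them.
\end{thm}
\begin{proof}
Let $p\geq5$ and $q=p-1$, and let $\mathcal K\subset S^3$ be any hyperbolic knot, with meridian $\mu$. Since $q\geq4$, the orbifold theorem \cite{BP,CHK} shows that the orbifold with underlying space $S^3$ and cone angle $2\pi/q$ along $\mathcal K$ is hyperbolic. Its group
$$\Lambda=\pi_1(S^3\setminus\mathcal K)/\langle\!\langle\mu^q\rangle\!\rangle$$
is therefore a cocompact lattice in $PSL_2(\C)$, in which $\mu$ has order $q$.

No group containing $\Lambda$ acts on a tree as in Theorem \ref{obstruction}. Indeed a torsion-free subgroup of finite index in $\Lambda$ has cohomological dimension $3$, and its virtually nilpotent subgroups are trivial or infinite cyclic. Such an action would make its cohomological dimension at most $2$.

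(i) Let $\Sigma\subset S^4$ be the $q$-twist spin of $\mathcal K$. By E. C. Zeeman \cite{Zee}, $\pi_1(S^4\setminus\Sigma)$ is obtained from $\pi_1(S^3\setminus\mathcal K)$ by making $\mu^q$ central, and $\mu$ becomes a meridian of $\Sigma$. Since $p$ and $q$ are coprime, the $p$-fold cyclic cover of $S^4$ branched along $\Sigma$ is diffeomorphic to $S^4$. This is a theorem of P. S. Pao \cite{Pao}, which completed work of C. Giffen \cite{Gif} and C. Gordon \cite{Gor}.

The deck transformations give a semifree $p$-standard $\Z_p$-action on $S^4$, and
$$\Gamma_q=\pi_1(S^4\setminus\Sigma)/\langle\!\langle\mu^q\rangle\!\rangle=\Lambda .$$
If $p>N(2)$, Theorem \ref{obstruction} excludes invariant Einstein metrics and solitons. By Mostow rigidity, $\Lambda$ determines the hyperbolic orbifold, and so determines $\mathcal K$ up to mirror image. Hence we get infinitely many topological types of actions.

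(ii) The manifold $M$ has a $T^2$-action whose orbit space is a polygonal disk \cite{OR}. The action is free over the interior, has circle isotropy over the edges, and has fixed points over the vertices. The subgroup $G=\Z_p\oplus\Z_p$ acts $p$-standardly. For this action $\pi_1(M_0/G)=\Z^2$, and the meridians are primitive vectors which generate $\Z^2$.

Choose a point over an edge, with stabilizer $H\cong\Z_p$. Identify $H$ with the group in (i) so that the tangent representations agree. Take the equivariant connected sum of $M$ with $G\times_HS^4$ along the orbit of this point. This adds $p$ standard spheres, so it gives a new $p$-standard action on the same smooth manifold $M$.

In the quotient, the operation is the connected sum of the branch surface with $\Sigma$. By van Kampen's theorem the new action has
$$\pi_1(M_0/G)=\Z^2*_{\Z}\pi_1(S^4\setminus\Sigma),\qquad \Gamma_q=(\Z_q\oplus\Z_q)*_{\Z_q}\Lambda ,$$
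both amalgamated along the meridian. Thus $\Gamma_q$ contains $\Lambda$, and Theorem \ref{obstruction} applies when $p^2>N(\chi(M))$.

Every one-ended subgroup of this amalgam is conjugate into $\Lambda$. So if two knots give isomorphic groups $\Gamma_q$, each of the two lattices embeds in the other. By Mostow rigidity and comparison of covolumes the embeddings are isomorphisms. We again get infinitely many topological types.

Finally, a smooth action topologically equivalent to one of ours is again $p$-standard, since this property is determined by the isotropy groups and the dimensions of the fixed sets of their subgroups. It has the same $\chi$, $|G|$, and $\Gamma_q$, which gives the last assertion.
\end{proof}

\begin{rmk}
On $S^4$, $\C P_2$, and $S^2\times S^2$, these actions can be chosen to have the same isotropy representations and the same action on homology as standard actions preserving the round, Fubini--Study, and product metrics. They differ from the standard actions only by a knot tied in the branch surface.

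Since the Ricci flow preserves symmetry, no solution of the normalized Ricci flow starting from a metric invariant under one of our actions can converge smoothly to a metric on $M$.

It would be interesting to know whether Theorem \ref{main}(i) holds for small $p$, and whether the order of the isometry group of every negative Einstein 4-manifold is bounded in terms of its Euler characteristic. By Theorem \ref{isom}, a sequence violating such a bound would have to collapse everywhere to dimension at most one.
\end{rmk}

\end{document}
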